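\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathptmx}
\usepackage[colorlinks=true]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{dfn}[lem]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Be}{Re}
\newcommand{\uhom}{\underline{\Hom}}
\newcommand{\bb}{\mathbb}
\newcommand{\cc}{\mathcal}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
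\newcommand{\Z}{\mathbb Z}
\newcommand{\MR}{M\mathbb R}

\begin{document}

\title{Correspondences and regular maps between spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every continuous map between unit spheres is shown to be a uniform limit of regular maps. This solves a problem of Bochnak and Kucharz. The proof recovers Real bordism from the real points of the varieties of correspondences associated with the ring spectrum $MGL$. It also shows that regular approximability of a map from any compact real algebraic set to a sphere depends only on the stable homotopy class of the map.
\end{abstract}

\maketitle
\thispagestyle{empty}
\pagestyle{plain}

\tableofcontents

\section{Introduction}

A map between real algebraic sets is regular if its components are quotients of polynomials whose denominators have no zeros on the source. Let $S^n\subset\R^{n+1}$ be the unit sphere. Polynomial maps between spheres are scarce: by Wood~\cite{Wood}, a polynomial map $S^n\to S^k$ is constant whenever $k<2^r\leq n$ for some $r$. A problem going back to Bochnak and Kucharz~\cite{BK1,BK2} asks whether \emph{every} continuous map $S^n\to S^k$ can be approximated by regular maps, or at least is homotopic to one. See also~\cite[Chapter~13]{BCR} and~\cite{BK3}.

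The answer is known to be positive for $k=1,2,4$, where $S^k$ is a projective line and the question is one about vector bundles~\cite{BK1}. It is also positive for $n\leq k$ and for various pairs with $n-k$ small~\cite{BK2,PT,BK3}. The two forms of the problem are equivalent by~\cite{BK3}. Banecki~\cite{Ban1} showed that the regular classes form a subgroup of $\pi_n(S^k)$, and that every map from a sphere to an orthogonal or unitary group is homotopic to a regular one. Kucharz~\cite{Kuc} solved the analogous problem for the larger class of continuous rational maps. To our knowledge the problem for regular maps has remained open. We solve it for all $n$ and $k$ in Theorem~\ref{main}.

The method comes from Garkusha's paper~\cite{Gar}. There a ring object $E$ and a morphism $\sigma:P\to T$ give rise to the sets of correspondences $\Hom(X\wedge P^{\wedge N},Y\wedge E_N)$. These sets are defined without passing to homotopy classes, and yet they recover stable homotopy theory, both motivic and classical. We take $E=MGL$, $P=(\bb P^1,\infty)$, $T=\bb A^1/(\bb A^1-\{0\})$, and for $Y$ the projective quadric with $Y(\R)=S^k$. By Garkusha--Neshitov~\cite{GN} and Elmanto--Hoyois--Khan--Sosnilo--Yakerson~\cite{EHKSY}, the correspondences to $Y$ are parametrised, up to motivic equivalence, by smooth varieties. We observe that these varieties are rational, and that their real points stabilise to the Real bordism space of $Y(\C)$ (Theorem~\ref{scanning}). Thus a bordism gives a homotopy of correspondences, and the homotopy can be approximated algebraically. A correspondence close to the graph of a map, together with some constant graphs, is turned into a regular map by adding up its values. The outcome is an approximation criterion for arbitrary compact sources (Theorem~\ref{criterion} and Corollary~\ref{stable}).

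To verify the criterion for the source $S^n$ we need two more results. In Section~\ref{moving} algebraic cobordism cycles are replaced by finite correspondences, using constructions of Koll\'ar and Voisin~\cite{KV}. In Section~\ref{quadrics} we prove that all the relevant Real bordism classes are algebraic. This rests on Rost's decomposition of motives of quadrics~\cite{Rost} and on the computation of Real bordism by Hu and Kriz~\cite{HK}. For a different use of bordism in algebraic approximation, that of submanifolds, we refer the reader to Benoist~\cite{Ben}.

\subsubsection*{Notation.}
Varieties are quasi-projective over $\R$, and $n,k\geq1$.
\vspace{0.08in}

\begin{tabular}{l|l}
$X_n$, $Q_n$ & the affine quadric $x_0^2+\cdots+x_n^2=1$ and its projective closure\\
$D_m$ & the projective quadric $x_1^2+\cdots+x_m^2=0$, so that $Q_n-X_n=D_{n+1}$\\
$Y$ & a smooth projective quadric of dimension $k$ with $Y(\R)\neq\emptyset$\\
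$\Omega^j(V)$, $\bb L$ & the group $MGL^{2j,j}(V)$ and the Lazard ring\\
$\alpha$, $\rho=1+\alpha$ & the sign and the regular representations of $C_2=\mathrm{Gal}(\C/\R)$\\
$\Be$ & the $C_2$-equivariant Betti realisation~\cite{HO}\\
$\MR$ & the Real bordism spectrum $\Be MGL$
\end{tabular}

\section{Regular maps to rational varieties}\label{rational}

The results of this section are due to Banecki~\cite{Ban2,Ban3} and build on the sprays of~\cite{BK3}. The proofs are short in the generality we need, so we include them.

\begin{lem}[Banecki]\label{retract}
Let $H\subset\bb A^m$ be a smooth rational closed subvariety and $y\in H(\R)$. There are a Zariski neighbourhood $U$ of $y$ in $\bb A^m$ and a morphism $U\to H$ which is the identity on $U\cap H$.
\end{lem}

\begin{proof}
Let $O$ be the local ring of $\bb A^m$ at $y$ and $I\subset O$ the ideal of $H$. Lifting birational coordinates on $H$ to $\bb A^m$ gives a rational map $F:\bb A^m\dashrightarrow H$ which restricts to the identity at the generic point of $H$. Write $F_i=x_i+p_i/q$ with $p_i\in I$ and $q\in O-I$. We may assume $q(y)=0$.

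Gabber's presentation lemma~\cite[Theorem~3.1.1]{CTHK}, applied to the divisor $q=0$ on $H$, gives the following. There are a local ring $B$ of $\bb A^{\dim H}$, an essentially \'etale local homomorphism $B\to O/I$, and $h\in B$ such that $h$ and $q$ generate the same ideal of $O/I$ and $B/h\cong O/(I,q)$. Lift this homomorphism to $B\to O$. The projection $O\to O/I$ and the composite
$$O\to O/(I,q)\cong B/h\to O/hO$$
agree in $O/(I,h)$. They define a homomorphism $O\to O/(I\cap hO)$. Lifting the images of the coordinates, we get an endomorphism $\tau$ of $O$ with $\tau\equiv\mathrm{id}$ modulo $I$ and $\tau(I,q)\subset hO$.

Write $\tau(q)=hu$. Reduction modulo the prime ideal $I$ shows that $u$ is a unit. Hence the functions $\tau(F_i)=\tau(x_i)+\tau(p_i)/\tau(q)$ belong to $O$. They satisfy the equations of $H$, and they restrict to $x_i$ on $H$.
\end{proof}

\begin{prop}\label{oka}
Let $H$ be a smooth rational variety and $X$ a compact real algebraic set. A continuous map $f:X\to H(\R)$ which is homotopic to a regular map is a uniform limit of regular maps. If $X$ is nonsingular and $f$ is of class $C^\infty$, the approximation can be made in the $C^\infty$-topology.
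\end{prop}

\begin{proof}
After removing a closed subset without real points, we may assume that $H$ is closed in $\bb A^m$. A retraction as in Lemma~\ref{retract} can be written as $F(x)=x+p(x)/e(x)$, where $U=\{e\neq0\}$ and the polynomial map $p$ vanishes on $H$. Put $s(y,v)=F(y+e(y)^2v)$ for $y\in H$, $v\in\bb A^m$. We have
$$e(y+e(y)^2v)=e(y)(1+e'(y,v)),\qquad p(y+e(y)^2v)=e(y)^2p'(y,v),$$
where $e',p'$ are polynomial and vanish for $v=0$. So $s$ is a morphism to $H$ defined near $H\times0$, and $s(y,0)=y$. Its derivative in $v$ at $(y,0)$ is surjective if $e(y)\neq0$.

Finitely many such sets $U$ cover $H(\R)$. Compose the corresponding maps $s$, giving each its own variable $v$. We get a morphism $s(y,v)$, defined near $H\times0$ in some $H\times\bb A^M$, with $s(y,0)=y$ and with surjective derivative in $v$ at all real points $(y,0)$. By the implicit function theorem there is a $C^\infty$-map $\xi$ from a neighbourhood of the diagonal of $H(\R)^2$ to $\R^M$ such that $s(y,\xi(y,y'))=y'$.

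Suppose $g:X\to H(\R)$ is regular and $(g,f)$ takes values in this neighbourhood. Approximate $\xi(g,f)$ by a polynomial map $v$. Then $s(g,v)$ is regular and approximates $f$, in the $C^\infty$-topology if $f$ is $C^\infty$. It follows that the uniform closure of the set of regular maps is open in the space of continuous maps. Being also closed, it is a union of homotopy classes.
\end{proof}

\section{Reconstructing Real bordism}\label{real}

We use the Gysin maps in $\Omega^*$ for projective local complete intersection (lci) morphisms of possibly singular schemes~\cite{DJK}. They are functorial, satisfy the projection formula and Tor-independent base change, and take the class $1$ of an effective Cartier divisor to the first Chern class of its line bundle. For smooth $X$, Atiyah duality identifies $[X_+,Y_+\wedge MGL]$ with $\Omega^k(X\times Y)$. Under this identification a morphism $X\to Y$ corresponds to its graph.

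\begin{dfn}[see~\cite{Gar,GN}]
For a smooth variety $X$ set
$$\Fr_N^{MGL}(X,Y):=\Hom(X_+\wedge\bb P^{\wedge N},Y_+\wedge MGL_N),$$
where $\Hom$ is taken in pointed Nisnevich sheaves. Let $\Fr^{MGL}(X,Y)$ be the colimit of these sets along $\sigma:(\bb P^1,\infty)\to T$.

Let $\Emb_N(X,Y)$ be the set of pairs $(Z,g)$, where $Z\subset\bb A^N_X$ is a closed subscheme which is finite, flat and lci over $X$, and $g:Z\to Y$ is a morphism. Put $\Emb(X,Y):=\colim_N\Emb_N(X,Y)$.
\end{dfn}

By Voevodsky's lemma~\cite[Section~3]{GP}, an element of $\Fr_N^{MGL}(X,Y)$ is given by the following data:
\begin{itemize}
\item[$\diamond$] a closed subset $Z\subset\bb A^N_X$, finite over $X$, and an \'etale neighbourhood $U$ of $Z$;
\item[$\diamond$] a map from $U$ to a Grassmannian of $N$-planes, and a section of the induced vector bundle with zero locus $Z$;
\item[$\diamond$] a morphism $g:U\to Y$.
\end{itemize}
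Keeping only the zero scheme and its map to $Y$ defines $\Fr^{MGL}(-,Y)\to\Emb(-,Y)$. There is also a tautological map $\theta$ from $\Fr^{MGL}(-,Y)$ to the infinite $\bb P^1$-loop space of $Y_+\wedge MGL$. For a finite pointed set $K$, write $Y\otimes K$ for the disjoint union of copies of $Y$ indexed by $K-\{*\}$. For a motivic spectrum $E$, write $\omega E$ for its underlying motivic $S^1$-spectrum.

\begin{thm}[Garkusha--Neshitov~\cite{GN}, see also~\cite{EHKSY}]\label{gn}
The $\Gamma$-object $K\mapsto\Fr^{MGL}(-,Y\otimes K)$ is special after motivic localisation, and $\theta$ identifies its Segal spectrum with $\omega(Y_+\wedge MGL)$. The maps $\Fr^{MGL}(-,Y\otimes K)\to\Emb(-,Y\otimes K)$ are motivic equivalences.
\end{thm}

Thus every $(Z,g)\in\Emb(X,Y)$ has a class $\theta(Z,g)\in\Omega^k(X\times Y)$.

\begin{lem}\label{gysin}
If $X$ is smooth and affine, then $\theta(Z,g)$ is the Gysin image of $1$ under $Z\to X\times Y$.
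\end{lem}

\begin{proof}
Since $Z$ is affine, its normal bundle in $\bb A^N_X$ is pulled back from a Grassmannian. This map and $g$ have smooth targets, so they extend to an affine \'etale neighbourhood $U$ of $Z$. Let $\cc E$ be the resulting bundle on $U$ and $\cc I$ the ideal of $Z$. Lift $\cc E^\vee|_Z\cong\cc I/\cc I^2$ to a map $\cc E^\vee\to\cc I$, and shrink $U$ until this map is onto. This lifts $(Z,g)$ to $\Fr_N^{MGL}(X,Y)$. So $\theta(Z,g)$ is represented by
$$X_+\wedge\bb P^{\wedge N}\to U/(U-Z)\to Y_+\wedge MGL_N.$$
The second arrow is the product of the class of $g$ and the pullback of the Thom class. By base change, the latter is the Gysin class of $Z\to U$ with supports in $Z$. The first arrow regards the product as a class on $X\times(\bb P^1)^N$ coming from $X_+\wedge\bb P^{\wedge N}$. On such classes the pushforward to $X$ is the inverse of the suspension isomorphism. Functoriality of Gysin maps finishes the proof.
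\end{proof}

The pairs $(Z,g)\in\Emb_N(-,Y)$ of degree $d$ are represented by an open subscheme $H^d_N$ of the Hilbert scheme of $d$ points on $\bb A^N\times Y$.

\begin{lem}\label{hilb}
For $N\geq2$ the variety $H_N^d$ is smooth and rational, and $H_N^d(\R)$ is connected.
\end{lem}

\begin{proof}
Finite lci subschemes of a smooth variety are unobstructed and smoothable. Hence $H_N^d$ is smooth and the irreducible locus of reduced $Z$ is dense. Choose an open subset $\bb A^k\subset Y$. Consider the pairs for which $g(Z)\subset\bb A^k$ and the first coordinate embeds $Z$ into $\bb A^1$. Such a pair is given by a monic polynomial of degree $d$ and $N-1+k$ polynomials of degree less than $d$. So these pairs form an open affine space.

By smoothness every component of $H^d_N(\R)$ contains a pair with $Z$ reduced. As $Y(\R)$ and $Y(\C)$ are connected, we can make $g$ constant with a prescribed real value. The family $x^2=t$ turns two conjugate points of $Z$ into two real points. Finally, the space of configurations of $d$ points in $\R^N$ is connected.
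\end{proof}

Let $r=(\Be-)^{C_2}$ be the real realisation of motivic spaces, and use the same letter for its extension to $S^1$-spectra. On spaces both $r$ and $\Be$ preserve colimits and finite products. For a motivic spectrum $E$, the counit of the adjunction defining $\omega$ gives a natural map to the genuine fixed points
$$c_E:r(\omega E)\to(\Be E)^{C_2}.$$

\begin{prop}\label{compare}
The map $c_E$ is an equivalence for $E=Y_+\wedge MGL$.
\end{prop}

\begin{proof}
We begin with $E=W_+\wedge H\Z$, where $W$ is smooth and projective. The argument follows the computation of $\Be H\Z$ in~\cite[Section~4]{HO}.

If $V$ is any variety, regarded as a presheaf on smooth varieties, then $\Be V\simeq V(\C)$. Indeed, taking complex or real points sends Nisnevich squares and abstract blow-up squares to homotopy pushouts. So $V\mapsto V(\C)$ extends to a colimit preserving functor on cdh sheaves. By resolution of singularities, $V$ is cdh-locally equivalent to the left Kan extension of its restriction to smooth varieties.

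By~\cite[Theorem~6.8]{SV} the presheaf $\Z_{tr}(W)$ is the group completion of $\coprod_d\Sym^dW$. Hence its realisation is the group completion of $\coprod_d\Sym^dW(\C)$, which is the topological free abelian group $\Z[W(\C)]$ by~\cite{LF}. This identification is natural in $W$ and respects the maps $W'\times\Z_{tr}(W)\to\Z_{tr}(W'\times W)$.

By~\cite{RO,VoeC}, the motivic localisations of the spaces $\Z_{tr}(W_+\wedge\bb P^{\wedge i})$ form an $\Omega$-spectrum representing $E$. Their realisations are the reduced groups $\widetilde\Z[W(\C)_+\wedge S^{i\rho}]$. These form an equivariant $\Omega$-spectrum by the equivariant Dold--Thom theorem~\cite{dS}. So $r(\Omega^\infty E)\to\Omega^\infty(\Be E)^{C_2}$ is an equivalence. The spectra $\omega E$ and $(\Be E)^{C_2}$ are connective, and $r$ commutes with bar constructions. Therefore $c_E$ is an equivalence. Passing to retracts gives the same result for $T^j\wedge Y_+\wedge H\Z$, $j\geq0$.

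By the Hopkins--Morel theorem~\cite{Hoy}, the $j$th slice of $MGL$ is a sum of copies of $T^j\wedge H\Z$. Moreover, $f_jMGL$ is generated under colimits and extensions by the spectra $T^j\wedge V_+$ with $V$ smooth. So for each $j$ the cofibre of $c_{Y_+\wedge MGL}$ is the cofibre of $c_{Y_+\wedge f_jMGL}$. The source of the latter map is $j$-connective by Morel's connectivity theorem. Its target is $j$-connective because the fixed points of $\Sigma^\infty S^{j\rho}\wedge V(\C)_+$ are. Hence the cofibre vanishes.
\end{proof}

Put
$$M^d:=\colim_NH_N^d(\R),\qquad M:=\coprod_{d\geq0}M^d,\qquad F_Y:=(Y(\C)_+\wedge\MR)^{C_2}.$$
By Theorem~\ref{gn}, $M$ underlies a special $\Gamma$-space. The sum of two families $Z,Z'$ in $\bb A^N$ is represented by the family $Z\times0\sqcup Z'\times1$ in $\bb A^{N+1}$. In particular, sums of regular families are regular.

A continuous map $h:X\to M$ has a class $\cl(h)\in[X_+,F_Y]$, given by $\theta$ and $c_{Y_+\wedge MGL}$. If $h$ is the map on real points of an algebraic family $(Z,g)$, then $\cl(h)$ is the restriction of $\Be\theta(Z,g)$ to the real points. We regard a map $f:X\to Y(\R)$ as a family of degree one. For $e\in\Z$ we write $\cl(h)+e$ for the sum of $\cl(h)$ and $e$ times the class of a constant family of degree one.

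\begin{thm}\label{scanning}
Let $M^\infty$ be the telescope of the maps $M^d\to M^{d+1}$ that add a point. Then $\Z\times M^\infty\simeq\Omega^\infty F_Y$. In particular, two maps from a finite complex to $M^d$ with the same class become homotopic after adding sufficiently many constant points.
\end{thm}

\begin{proof}
Theorem~\ref{gn} and Proposition~\ref{compare} show that $\Omega^\infty F_Y$ is the group completion of $M$. By Lemma~\ref{hilb}, $\pi_0M=\bb N$. The telescope of an $E_\infty$-space along an element $x$ is the localisation at $x$ as soon as the cyclic permutation of $x+x+x$ is a trivial loop in the telescope~\cite[Proposition~5.1]{BEHKSY}.

To check this condition, take $g$ constant and put $z=u+iv$. Let $Z_t\subset\bb A^2$ be given by the real and imaginary parts of the equation $z^2=t\bar z$:
$$u^2-v^2=tu,\qquad 2uv=-tv.$$
The leading forms have no common nontrivial zero, so this is a finite flat lci family of degree four. Each $Z_t$ is invariant under rotation through $2\pi/3$. Rotating it through the angles from $0$ to $2\pi/3$ gives a loop in $M^4$. The scheme $Z_1$ consists of the origin and the three cube roots of unity, and its loop permutes the latter cyclically. The loop of $Z_0$ is constant, because $Z_0$ is invariant under all rotations.
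\end{proof}

We can now pass from correspondences back to maps.

\begin{thm}\label{criterion}
Let $X$ be a compact real algebraic set and $f:X\to Y(\R)$ a continuous map. Suppose there is a regular map $h:X\to H_N^d(\R)$ with $\cl(h)=\cl(f)+d-1$. Then $f$ is a uniform limit of regular maps.
\end{thm}

\begin{proof}
Write the equation of $Y$ as $x_0x_{k+1}=q(x)$, where $x=(x_1,\ldots,x_k)$ and $q(x)=\langle x,x\rangle$ for a symmetric bilinear form. The vector group $A=\bb A^k$ acts on $Y$ by
$$t\cdot(x_0:x:x_{k+1})=(x_0:x+x_0t:x_{k+1}+2\langle x,t\rangle+x_0q(t)).$$
We identify $A$ with the open orbit $\{x_0\neq0\}$.

Let $V\subset Y^d$ be the open set of tuples with at most one entry outside $A$. Addition $A^d\to A$ extends to a symmetric morphism $V\to Y$, in which $d-1$ entries lying in $A$ act on the remaining one. Let $U\subset H^d_N$ be the open set of pairs such that $Z$ is \'etale and at most one geometric point of $Z$ is mapped outside $A$. By descent along the torsor of orderings of $Z$, we get a morphism
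$$\Sigma:U\to Y,\qquad(Z,g)\mapsto\sum_{z\in Z}g(z).$$

Let $h_f$ be the family consisting of $d$ fixed distinct real points of $\bb A^N$, with values $f(x),0,\ldots,0$. By Theorem~\ref{scanning} we may assume that $h_f$ and $h$ are homotopic in $H^d_N(\R)$, after adding constant points to $h$ and increasing $d$ and $N$. By Lemma~\ref{hilb} and Proposition~\ref{oka}, $h_f$ is a uniform limit of regular maps $h_i$. The image of $h_f$ lies in $U(\R)$, hence so does that of $h_i$ for large $i$. The regular maps $\Sigma h_i$ converge to $\Sigma h_f=f$.
\end{proof}

\begin{cor}\label{stable}
Let $X$ be a compact real algebraic set. A continuous map $X\to S^k$ which is stably homotopic to a regular map is a uniform limit of regular maps.
\end{cor}

\begin{proof}
Take $Y=Q_k$. The class $\cl(f)=f^*\cl(\mathrm{id})$ depends only on $\Sigma^\infty f_+$. So Theorem~\ref{criterion} applies with $d=1$.
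\end{proof}

\section{Moving cobordism cycles}\label{moving}

On smooth varieties $\Omega^*$ is the algebraic cobordism of Levine and Morel~\cite{Lev,Hoy}. In particular, $\Omega^*(V)$ is generated by projective morphisms from smooth varieties, and $\Omega^*(\spec\R)=\bb L$. The kernel of $\Omega^0(V)\to CH^0(V)$ is nilpotent.

In this section we adapt to cobordism two constructions which Koll\'ar and Voisin~\cite{KV} use for Chow groups.

\begin{dfn}
For a smooth projective variety $V$, let $\cc F(V)\subset\Omega^*(V)$ be the subgroup generated by the classes $\pi_*(c_1(L_1)\cdots c_1(L_l))$. Here $l\geq0$, the morphism $\pi:B\to V$ is projective, flat and lci of constant relative dimension, and the $L_i$ are line bundles on $B$.
\end{dfn}

By base change and the projection formula, $\cc F(V)$ is a graded subring. These subrings are preserved by arbitrary pullbacks and by flat pushforwards.

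\begin{lem}\label{point}
If $i:D\to V$ is the inclusion of a smooth divisor, then $i_*\cc F(D)\subset\cc F(V)$. The class of any real point of $V$ belongs to $\cc F(V)$.
\end{lem}

\begin{proof}
Let $m=\dim V$. Let $B$ be the blow-up of $D\times V$ along the graph of $i$, with exceptional divisor $E$ and projections $p_1:B\to D$, $p_2:B\to V$. A geometric fibre of $p_2$ is either $D$ or the union of $\bb P^{m-1}$ and the blow-up of $D$ at a point. So $p_2$ is an equidimensional morphism of smooth varieties, and hence is flat.

Put $\xi=c_1(\cc O(-E))$ and $u=(p_1|_E)_*(\xi^{m-1})\in\cc F(D)$. The image of $u$ in $CH^0(D)$ is $1$. Thus $1-u$ is nilpotent and $u^{-1}\in\cc F(D)$. For $x\in\cc F(D)$ the projection formula gives
$$i_*x=p_{2*}\bigl(p_1^*(xu^{-1})\cdot c_1(\cc O(E))\cdot\xi^{m-1}\bigr)\in\cc F(V).$$
By Bertini's theorem a real point is the last member of a chain of smooth subvarieties of $V$, each a divisor in the preceding one. This gives the second statement.
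\end{proof}

\begin{prop}\label{finite}
The group $\Omega^k(Q_n\times Y)$ is generated by the Gysin classes of morphisms $Z\to Q_n\times Y$ such that $Z\to Q_n$ is finite, flat and lci.
\end{prop}

\begin{proof}
Consider a generator $(p,g):V\to Q_n\times Y$, where $V$ is smooth and projective of dimension $n$. The algebraic group $G=SO(n+1,1)$ acts transitively on the geometric points of $Q_n$. Choose a smooth projective compactification $\bar G$ which is equivariant for left translations. Take the closure in $\bar G\times V\times Q_n$ of the graph of
$$G\times V\to Q_n,\qquad(\gamma,v)\mapsto\gamma\,p(v).$$
Let $W$ be a projective $G$-equivariant resolution of this closure which is an isomorphism over $G\times V$.

The morphism $W\to Q_n$ is equivariant, and hence smooth. The morphism $W\to\bar G$ is smooth over $1\in G$, with fibre $V$. By Lemma~\ref{point} the class of this fibre lies in $\cc F(W)$. Its pushforward along $W\to Q_n\times Y$ is our generator. Comparing degrees, we see that the generator is an integral combination of pushforwards of classes
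\begin{equation}\label{monomial}
c_1(L_1)\cdots c_1(L_l)\in\Omega^l(B)
\end{equation}
along morphisms $B\to Q_n\times Y$, where $B\to Q_n$ is projective, flat and lci of relative dimension $l$.

Call a line bundle on $B$ positive if it is a tensor product of $n+1$ very ample bundles. Every line bundle is a quotient of two positive ones. By the formal group law, its first Chern class is a polynomial over $\bb L$ in first Chern classes of positive bundles. The group $\bb L$ is generated by smooth projective varieties, and a coefficient $[B']$ is absorbed by replacing $B$ with $B\times B'$. We may therefore assume that the $L_i$ in~\eqref{monomial} are pulled back from positive bundles on the first factor.

If $\dim B'>0$, these pullbacks are no longer ample, so we repeat the procedure on $B\times B'$. It remains to arrange that the repetition stops. The ring $\bb L$ is generated by projective spaces and Milnor hypersurfaces. So a coefficient of positive degree may be written as a combination of varieties $B'$ with a real point. To avoid any further expansion, we use the following form of the procedure, with a descending induction on the degree of the coefficient.

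For a fixed $B$, let $J\subset\Omega^*(B)$ be the ideal generated by all first Chern classes in the $\bb L$-subalgebra they generate. It is nilpotent. We claim that every class $[B']\cdot x$ of degree $l$, where $x$ is a monomial of length $l+e$ in first Chern classes and $e=\dim B'$, pushes forward to a combination of finite classes. The claim is trivial for large $e$. Assume it for all larger values of $e$. By the formal group law we may then take the bundles $L_1,\ldots,L_{l+e}$ occurring in $x$ to be positive.

Choose a positive bundle $L'$ on $B'$, and for $t=(t_1,\ldots,t_{l+e})$ with all $t_i\geq1$ put
$$x(t)=\mathrm{pr}_{B*}\prod_ic_1(L_i\boxtimes L'^{\otimes t_i})\in\Omega^l(B).$$
The same formula defines $x(t)$ for all integral $t$, and $x(0)=[B']\cdot x$. Since first Chern classes are nilpotent, the formal group law shows that $x(t)$ is a numerical polynomial in $t$. That is, its finite differences of sufficiently high order vanish. Hence $x(0)$ is an integral combination of the $x(t)$ with all $t_i\geq1$. For these $t$ the bundles $L_i\boxtimes L'^{\otimes t_i}$ on $B\times B'$ are positive. So the claim, and with it the proposition, reduces to the case where all bundles in~\eqref{monomial} are positive.

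In that case suppose $l>0$, and let $C$ be an irreducible component of a geometric fibre of $B\to Q_n$. The sections of $L_l$ vanishing on $C$ form a subspace of codimension greater than $n$. As $\dim Q_n=n$, a general real section vanishes on no such component. The fibres are Cohen--Macaulay, so the zero scheme of this section is a relative Cartier divisor. It is flat and lci over $Q_n$ of relative dimension $l-1$. After $l$ such steps,~\eqref{monomial} is represented by a subscheme which is finite, flat and lci over $Q_n$.
\end{proof}

\section{Real bordism of quadrics}\label{quadrics}

Homotopy groups of $C_2$-spectra are equivariant and $RO(C_2)$-graded. By restriction we mean the map to the underlying nonequivariant homotopy groups. Let $a\in\pi_{-\alpha}\MR=\pi_{-\rho+1}\MR$ be the class of the inclusion $S^0\to S^\alpha$. Let $v_0=2,v_1,v_2,\ldots\in\bb L_{(2)}$ be the Hazewinkel generators, and put $I_r=(v_0,\ldots,v_{r-1})$.

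\begin{thm}[Hu--Kriz~\cite{HK}, see also~\cite{GM}]\label{hk}
The following statements are true:
\begin{enumerate}
\item restriction identifies $\pi_{*\rho}\MR$ with $\bb L=\pi_{2*}MU$, and $\pi_{*\rho-1}\MR=0$;
\item for $s>0$ the $\bb L_{(2)}$-module $\pi_{*\rho+s}\MR_{(2)}$ is generated by $a^s$ and by elements $a^fv_i(t)$ with
$$i\geq0,\quad t\geq1,\quad 0\leq f\leq2^{i+1}-2,\quad s=2^{i+2}t+f,$$
where $v_i(t)$ restricts to $\pm v_i$;
\item the annihilator of $a^{2^r-1}$ in $\bb L_{(2)}$ is $I_r$.
\end{enumerate}
\end{thm}

Let $S(m\alpha)$ be the sphere $S^{m-1}$ with the antipodal action.

\begin{lem}\label{antipodal}
Let $r\geq2$, $m=2^r-1$ and $N=S(m\alpha)_+\wedge\MR_{(2)}$. Then $\pi_{*\rho-1}N=0$, and the augmentation $\delta:\pi_{*\rho}N\to\bb L_{(2)}$ has image $I_r$. Restriction maps $\ker\delta$ isomorphically onto $I_{r-1}\cdot x$, where $x$ generates the reduced $MU_{(2)}$-homology of $S^{m-1}$.
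\end{lem}

\begin{proof}
Write $\Pi_s=\pi_{*\rho+s}\MR_{(2)}$. The cofibre sequence $S(m\alpha)_+\to S^0\to S^{m\alpha}$ gives an exact sequence
$$\Pi_1\xrightarrow{a^m}\Pi_{m+1}\to\pi_{*\rho}N\xrightarrow{\delta}\Pi_0\xrightarrow{a^m}\Pi_m\to\pi_{*\rho-1}N\to\Pi_{-1}=0.$$
If $m=2^{i+2}t+f$ with $t\geq1$ and $f\geq0$, then $f\equiv-1$ modulo $2^{i+2}$. So $\Pi_m=a^m\Pi_0$ by Theorem~\ref{hk}(2). Together with Theorem~\ref{hk}(3) this proves the first two assertions.

The cofibre sequence $C_{2+}\to S^0\to S^\alpha$ shows that the kernel of restriction on $\Pi_{m+1}$ is $a\Pi_m$. We have $a\Pi_m=a^{m+1}\Pi_0=a^m\Pi_1$. Thus $\ker\delta=\Pi_{m+1}/a^m\Pi_1$ is mapped injectively. Its image is generated by the $v_ix$ for which $2^{i+2}$ divides $2^r$, that is, for which $i\leq r-2$.
\end{proof}

\begin{dfn}
An $MGL$-module $N$ over $\R$ is \emph{good} if, for all $j\in\Z$, the map $\pi_{2j,j}N\to\pi_{j\rho}\Be N$ is surjective and $\pi_{j\rho-1}\Be N=0$. We say that $N$ is \emph{good at $2$}, respectively \emph{away from $2$}, if this holds after tensoring with $\Z_{(2)}$, respectively $\Z[1/2]$.
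\end{dfn}

These properties are preserved by finite sums and by the twists $T^j\wedge-$. The module $MGL$ is good by Theorem~\ref{hk}(1). The module $MGL\wedge\spec\C_+$ is good, because $\pi_{j\rho+i}(C_{2+}\wedge\MR)=\pi_{2j+i}MU$ and the fundamental class of $\spec\C$ realises to a generator.

Let $R_r$ be the Rost motive of the sum of $2^r$ squares, and put $b_r=2^{r-1}-1$. We recall the facts we need about it.
\begin{itemize}
\item[$\diamond$] $R_1$ is the motive of $\spec\C$. For $r\geq2$, $R_r$ is a summand of the Chow motive of the $b_r$-dimensional quadric $D_{2^{r-1}+1}$, and over $\C$ it is the sum of the bottom and the top Tate summands~\cite{Rost}.
\item[$\diamond$] For $r\geq2$ there is a triangle $\cc X_r(b_r)[2b_r]\to R_r\to\cc X_r$, where $\cc X_r$ is the motive of the \v Cech simplicial scheme of $D_{2^{r-1}+1}$~\cite[Theorem~4.4]{VoeM}.
\item[$\diamond$] The motive of any smooth projective real quadric is a sum of twists of $\Z$ and of the $R_r$. Indeed, up to sign the anisotropic part of a real form is a sum of squares, which is an excellent form. So Rost's decomposition applies~\cite{Rost,KM}.
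\end{itemize}
By~\cite[Section~2]{VY}, idempotents and isomorphisms of Chow motives lift to cobordism motives. The latter form a full subcategory of the homotopy category of $MGL$-modules. Let $\widetilde R_r$ be the lift of $R_r$. Its algebraic cobordism groups are computed in~\cite{VY}, and the same ideals $I_r$ appear there.

\begin{prop}\label{rost}
For $r\geq2$ the module $\widetilde R_r$ is good at $2$.
\end{prop}

\begin{proof}
Put $b=b_r$, $m=2b+1=2^r-1$ and $P_i=D_{2^i+1}$, so that $P_0\subset\cdots\subset P_{r-1}$. Let $p:MGL\wedge(P_{r-1})_+\to\widetilde R_r$ be the projection, and let $\epsilon:\widetilde R_r\to MGL$ be the restriction of the augmentation. The composite $\epsilon p$ is an element of $\Omega^0(P_{r-1})$ with image $1$ in $CH^0$, and hence is a unit. Precompose $p$ with multiplication by its inverse. Then $\epsilon p$ is the augmentation, and the map of Chow motives induced by $p$ is unchanged.

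A Pfister form is hyperbolic over its function field, so there is a rational map $D_{m+1}\dashrightarrow P_{r-1}$. A resolution of its graph, followed by $p$, gives a map $MGL\wedge(D_{m+1})_+\to\widetilde R_r$. We normalise it in the same way, so that its composite with $\epsilon$ is the augmentation. The formula $y\mapsto(1:iy)$ defines an equivariant map $S(m\alpha)\to D_{m+1}(\C)$. We obtain a map of augmented $\MR$-modules
$$\phi:S(m\alpha)_+\wedge\MR\to\Be\widetilde R_r.$$

We claim that $\phi$ is a $2$-local equivalence. Extend scalars along the realisation of $MGL\to H\Z/2$. The underlying cohomology of either side is then $\bb F_2$ in degrees $0$ and $2b$, and $\phi$ is an isomorphism in degree $0$. The Borel cohomology of either side vanishes in large degrees, because $C_2$ acts freely on $S(m\alpha)$ and on $P_{r-1}(\C)$. So in both Borel spectral sequences the differential $d_{2b+1}$ is nonzero on the class of degree $2b$. By naturality, $\phi$ is an isomorphism in degree $2b$ as well. The underlying $MU$-modules are connective and of finite type, so the underlying map of $\phi$ is a $2$-local equivalence. The geometric fixed points of both sides vanish, and the claim follows.

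Now localise at $2$ and identify $\Be\widetilde R_r$ with the spectrum $N$ of Lemma~\ref{antipodal}. It remains to show that $\pi_{*\rho}N$ is generated over $\bb L_{(2)}$ by algebraic classes. Let $w_i$, $0\leq i\leq r-1$, be the realisation of $p_*[P_i]$. Then $\delta(w_i)=[P_i]$, and this element belongs to $I_r$.

We have $[P_0]=2$. For $i>0$ the quadric $P_i$ has odd dimension $d=2^i-1$, and its additive Chern number is $s_d=2(d+2-2^d)\equiv2$ modulo $4$. On the other hand, $s_d$ is divisible by $4$ on the elements of $I_i$ of dimension $d$. Hence $[P_i]$ is a unit multiple of $v_i$ modulo $I_i$. Therefore
$$I_j=([P_0],\ldots,[P_{j-1}])\quad\text{for }j\leq r.$$
In particular, the $w_i$ generate $\pi_{*\rho}N$ modulo $\ker\delta$.

For $i\leq r-2$ the coefficient of $x$ in the restriction of $w_i$ is zero, since $\dim P_i<b$. For $i=r-1$ it is a unit, since $R_r$ contains the top Tate summand of $P_{r-1}$ over $\C$. So the algebraic classes
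$$[P_i]w_{r-1}-[P_{r-1}]w_i\in\ker\delta,\qquad 0\leq i\leq r-2,$$
restrict to unit multiples of $[P_i]x$. By Lemma~\ref{antipodal} they generate $\ker\delta$.
\end{proof}

\begin{cor}\label{product}
If $V$ is a product of two smooth projective real quadrics, then $N=MGL\wedge V_+$ is good.
\end{cor}

\begin{proof}
The variety $V_\C$ is cellular, so $N\wedge\spec\C_+$ is a sum of twists of $MGL\wedge\spec\C_+$ and is good. The map $N\wedge\spec\C_+\to N$ realises to $C_{2+}\wedge\Be N\to\Be N$. This is surjective on the groups $\pi_{j\rho+i}[1/2]$, because its cofibre map is multiplication by $a$, and $2a=0$ in $\pi_{-\alpha}\MR$. Hence $N$ is good away from $2$.

Suppose $r\leq s$ and $s\geq2$. Since $D_{2^{r-1}+1}$ maps to $D_{2^{s-1}+1}$, we have $R_r\otimes\cc X_s\cong R_r$. We get a triangle
$$R_r(b_s)[2b_s]\to R_r\otimes R_s\to R_r.$$
It splits, because there are no morphisms of positive degree between Chow motives. Also $R_1\otimes R_1\cong R_1\oplus R_1$. So the motive of $V$ is a sum of twists of $\Z$ and of Rost motives. Lifting this decomposition and using Proposition~\ref{rost}, we see that $N$ is good at $2$.
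\end{proof}

\begin{thm}\label{algebraic}
Realisation followed by restriction to $S^n=Q_n(\R)$ gives a surjection
$$\Omega^k(Q_n\times Y)\to[S^n_+,F_Y].$$
\end{thm}

\begin{proof}
Put $E=Y_+\wedge MGL$. Homotopy purity and Atiyah duality give a cofibre sequence
$$T^{-n}\wedge(D_{n+1})_+\wedge E\to\uhom((Q_n)_+,E)\to\uhom((X_n)_+,E),$$
whose middle term is $T^{-n}\wedge(Q_n)_+\wedge E$. The first two terms are good by Corollary~\ref{product}. Hence $\pi_{0,0}$ of the middle term, which is $\Omega^k(Q_n\times Y)$, maps onto $\pi_0$ of the realisation of the third.

By purity $\Sigma^\infty(X_n)_+$ is dualisable, and $\Be$ is symmetric monoidal. So the last group is the group of equivariant stable maps $X_n(\C)_+\to\Be E$. The space $X_n(\C)$ is the tangent bundle of $S^n$, with conjugation acting by $-1$ on the fibres. It is therefore equivariantly equivalent to $S^n$ with the trivial action, and the group in question is $[S^n_+,F_Y]$.
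\end{proof}

\section{Regular maps between spheres}\label{spheres}

The preceding sections combine to give the main result of the paper.

\begin{thm}\label{main}
Let $n,k\geq1$. Every continuous map $S^n\to S^k$ is a uniform limit of regular maps, and every $C^\infty$-map is a limit of regular maps in the $C^\infty$-topology. In particular, every element of $\pi_n(S^k)$ is represented by a regular map. The approximation statements remain true with $S^k$ replaced by $Y(\R)$, for any smooth projective real quadric $Y$ of positive dimension.
\end{thm}

\begin{proof}
The sphere $S^k$ is the real locus of $Q_k$, so it suffices to treat a continuous map $f:S^n\to Y(\R)$. By Theorem~\ref{algebraic} the class $\cl(f)$ comes from $\Omega^k(Q_n\times Y)$. By Proposition~\ref{finite} it comes from a difference $[Z_+]-[Z_-]$, where $Z_\pm\to Q_n\times Y$ are finite, flat and lci over $Q_n$. Let $d_\pm$ be their degrees. Restrict $Z_\pm$ to the affine variety $X_n$ and embed them into some $\bb A^N_{X_n}$. We get regular maps $h_\pm:S^n\to H_N^{d_\pm}(\R)$, and Lemma~\ref{gysin} gives
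$$\cl(f)=\cl(h_+)-\cl(h_-).$$

By Theorem~\ref{scanning} we have $[S^n_+,F_Y]=\Z\oplus\pi_nF_Y$, where the first component is the degree of a family. Thus $d_+-d_-=1$. A linear reflection $\iota$ of $S^n$ fixing the base point acts by $-1$ on $\pi_nF_Y$. Therefore $\cl(h_-)+\cl(h_-\iota)=2d_-$. The sum $h$ of the families $h_+$ and $h_-\iota$ is regular, has degree $d=1+2d_-$, and satisfies $\cl(h)=\cl(f)+d-1$.

By Theorem~\ref{criterion}, $f$ is a uniform limit of regular maps. Sufficiently close maps to a compact manifold are homotopic, so $f$ is homotopic to a regular map. The $C^\infty$-statement now follows from Proposition~\ref{oka} applied to $H=Y$.
\end{proof}

\begin{rem}
Regular maps cannot be replaced by polynomial ones, by the theorem of Wood quoted in the introduction. In our proof the denominators arise only in Theorem~\ref{criterion}. Nor can the source be arbitrary, since every regular map $S^1\times S^1\to S^2$ is null-homotopic~\cite{BK2}. What is special about the source $S^n$ is Theorem~\ref{algebraic}.
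\end{rem}

\end{document}
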